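\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\let\eps\varepsilon
\def\H{\mathbb{H}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\U{\mathcal{U}}
\def\Q{\mathcal{Q}}
\def\T{\mathcal{T}}
\def\V{\mathcal{V}}
\def\K{\mathcal{K}}
\def\C{\mathcal{C}}
\def\E{\mathcal{E}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\len}{len}

\title{Sharp thresholds for voracious critical bootstrap percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
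The critical probability of every critical bootstrap percolation model in two dimensions is known up to a constant factor. Sharp thresholds have been established only for a class of symmetric balanced models and for a few particular unbalanced ones, such as the Duarte model. We prove a sharp threshold for every voracious balanced model, and for every voracious unbalanced model in which the closure of $k$ sites has perimeter $O(k)$. No symmetry is assumed, the difficulty is arbitrary, and drift is allowed. In both cases the constant is identified by a variational formula.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the sharp threshold for a large class of critical monotone cellular automata in two dimensions. Bollob\'as, Duminil-Copin, Morris and Smith~\cite{Duarte} did this for the Duarte model, as a step towards a general theory of such thresholds. Our theorem treats balanced and unbalanced models, with or without drift, and its hypotheses involve neither symmetry nor the particular form of the rules.

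We state the result first, and discuss earlier work in Section~\ref{sec:history}. An \emph{update family} $\U$ is a finite collection of finite subsets of $\Z^2\setminus\{0\}$, called \emph{rules}. Starting from a set $A$ of infected sites, a site $z$ becomes infected once $z+X$ is infected for some $X\in\U$. The \emph{closure} $[A]$ is the set of eventually infected sites, and $A$ is \emph{closed} if $[A]=A$. Throughout, $A$ contains each site independently with probability $p$. On the torus $\Z_n^2$, set
\[
p_c(\Z_n^2,\U):=\inf\big\{p:\P_p\big([A]=\Z_n^2\big)\ge 1/2\big\}.
\]

For $u\in S^1$, let $\H_u=\{z\in\Z^2:\langle z,u\rangle<0\}$ and $\ell_u=\{z\in\Z^2:\langle z,u\rangle=0\}$. The direction $u$ is \emph{stable} if $\H_u$ is closed. A finite set $Z$ \emph{spreads along $u$} if $[\H_u\cup Z]\setminus\H_u$ is infinite. The \emph{difficulty} $\alpha(u)$ is $0$ if $u$ is unstable, is the least size of a set that spreads along $u$ if $u$ is an isolated stable direction, and is $\infty$ otherwise. Let
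\[
\alpha=\alpha(\U):=\min_{C}\,\max_{u\in C}\,\alpha(u),
\]
where $C$ runs over the open semicircles. The family is \emph{critical} if $1\le\alpha<\infty$. A critical family is \emph{balanced} if $\alpha(u)\le\alpha$ on some closed semicircle, and \emph{unbalanced} otherwise. In the unbalanced case both endpoints $\pm u^*$ of an optimal semicircle have difficulty greater than $\alpha$, since otherwise we could rotate it slightly. This determines the pair $\pm u^*$. We say that $u\in\{u^*,-u^*\}$ has \emph{drift} if $\alpha(u)=\infty$.

\begin{definition}\label{def:vor}
A critical family is \emph{voracious} if $[\H_u\cup Z]$ contains a half-line of $\ell_u$ whenever $Z$ spreads along $u$ and either $|Z|=\alpha(u)=\alpha$, or the family is unbalanced and $u$ has drift. It has \emph{linear perimeter} if, for every finite $Z$, the number of edges of $\Z^2$ leaving $[Z]$ is $O(|Z|)$.
\end{definition}

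\begin{theorem}\label{thm:main}
Let $\U$ be a voracious critical update family of difficulty $\alpha$.
\begin{enumerate}
\item If $\U$ is balanced, then
\[
p_c(\Z_n^2,\U)=\bigg(\frac{\lambda+o(1)}{2\log n}\bigg)^{1/\alpha},
\]
where $\lambda\in(0,\infty)$ is given by~\eqref{eq:lambdabal}.
\item If $\U$ is unbalanced and has linear perimeter, then
\[
p_c(\Z_n^2,\U)=\bigg(\frac{\lambda+o(1)}{2\alpha^2}\cdot\frac{(\log\log n)^2}{\log n}\bigg)^{1/\alpha},
\]
where $\lambda\in(0,\infty)$ is given by~\eqref{eq:lambdaunbal}.
\end{enumerate}
\end{theorem}

The hypotheses are often easy to check. In Section~\ref{sec:open} we do so for the following families.

\begin{cor}\label{cor:examples}
Theorem~\ref{thm:main} applies to every critical family of the following kinds.
\begin{enumerate}
\item[$(a)$] The rules lie in the axes and, for some $a,b\ge1$, each contains at least half of the cross $\{(i,0):0<|i|\le a\}\cup\{(0,j):0<|j|\le b\}$. This includes every critical family whose rules consist of nearest neighbours of the origin.
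\item[$(b)$] The rules are the sets consisting of half of $K\setminus\{0\}$, where $K$ is the set of sites in a bounded convex set symmetric about the origin, and $K$ is not contained in a line.
\end{enumerate}
\end{cor}

The constant in the unbalanced case arises as follows. Take $u^*$ to be vertical. A droplet of height $c\,p^{-\alpha}\log(1/p)$ can reach width $p^{-\alpha-\chi(c)}$ at negligible cost, where $\chi$ is an explicit piecewise linear function. To grow vertically, it looks for small sets of infected sites along its top or bottom. Without drift, each set may lie anywhere along the side. With drift, the sets must appear in order, and each has only about $p^{-\chi(c)}$ possible positions. If there are $p^{-\xi}$ positions, then a row costs $p^{\varphi(\xi)}$, where $\varphi$ solves a deterministic optimization problem. The constant $\lambda$ is the integral over $c$ of this exponent.

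The main obstacle is the matching lower bound. In~\cite{Duarte} it rests on an exact extremal inequality, which says that a connected infected set of a given height needs as many sites as a growing droplet of that height. For general rules this fails, since a thin chain of infected sites may be much cheaper than a droplet. Our main new idea is to follow only those parts of the infection that carry many disjoint paths. By Menger's theorem, the other parts can be cut off at negligible cost. The perimeter hypothesis shows that what remains can be completed to genuine growth by adding a few sites. We never need to know the optimal way to grow.

\subsection{Background and motivation}\label{sec:history}

Aizenman and Lebowitz~\cite{AL} found the order of $p_c$ for the two-neighbour model, and Holroyd~\cite{Hol} found its sharp threshold; see~\cite{HLR} for the $k$-cross models. Gravner and Griffeath~\cite{GG} studied symmetric threshold rules, and the notion of voracity goes back to their work. General update families were introduced by Bollob\'as, Smith and Uzzell~\cite{BSU}. For these, the order of $p_c$ was determined by Bollob\'as, Duminil-Copin, Morris and Smith.

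\begin{theorem}[\cite{BDMS}]\label{thm:BDMS}
Let $\U$ be critical. Then $p_c(\Z_n^2,\U)^\alpha$ is of order $1/\log n$ if $\U$ is balanced, and of order $(\log\log n)^2/\log n$ if $\U$ is unbalanced.
\end{theorem}

We use this theorem only to see that $\lambda>0$. The problem of making it sharp was raised in~\cite{BDMS}, and appears as Conjecture~6.1 of Duminil-Copin and Hartarsky~\cite{DH}. Their paper, which supersedes a draft by Duminil-Copin and Holroyd, contains the most general previous result: a sharp threshold (stated for the infection time) for balanced voracious families with $\U=-\U$. They propose non-symmetric balanced voracious families as a further step, and part~(1) of Theorem~\ref{thm:main} settles that case. For unbalanced families, sharp thresholds were known for the anisotropic models of Duminil-Copin and van Enter~\cite{DE}, and for the Duarte model and its modification~\cite{Duarte}, following work of Mountford~\cite{Mount}. All of these have $\alpha=1$. Part~(2) is, to our knowledge, the first general result for unbalanced families.

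We do not settle the problem for all critical families. In particular, Problem~7.2 of~\cite{Duarte} asks about all rules contained in the axes, and Corollary~\ref{cor:examples} answers it only in part.

The paper is organised as follows. In Section~\ref{sec:upper} we define the constants and prove the upper bounds. Section~\ref{sec:tools} collects the tools for the lower bounds. Section~\ref{sec:crossings}, on vertical crossings, is the heart of the paper. We prove the lower bound for unbalanced families in Section~\ref{sec:unbal}, and for balanced families in Section~\ref{sec:bal}. Section~\ref{sec:open} contains examples and open problems.

\section{The constants and the upper bound}\label{sec:upper}

From now on $\U$ satisfies the hypotheses of Theorem~\ref{thm:main} and $p$ is sufficiently small. Implicit constants never depend on $p$. Set
\[
N:=p^{-\alpha},\qquad L:=\log\frac1p,\qquad
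\Phi:=\begin{cases}N&\text{if $\U$ is balanced,}\\ NL^2&\text{if $\U$ is unbalanced.}\end{cases}
\]
Fix an integer $R$ larger than the diameter of $X\cup\{0\}$ for every rule $X$. Two sites are \emph{adjacent} if their distance is at most $R$. Paths and components always refer to this adjacency. We use the inequalities of Harris, van den Berg--Kesten (BK) and Janson freely, and we ignore rounding where it is harmless. The aim of this section is the following bound.

\begin{prop}\label{prop:upper}
Let $\eps>0$ and $\beta:=\alpha+R+1$. There is a box of side $p^{-O(1)}$ such that, with probability at least $e^{-(\lambda+\eps)\Phi}$, the sites of $A$ in this box infect a square of side $p^{-\beta}$.
\end{prop}

\subsection{Half-planes and polygons}

Let $\Q$ consist of the four axis directions and all directions perpendicular to a site of a rule. Each open arc between consecutive elements of $\Q$ is entirely stable or entirely unstable, and the set of unstable directions is open. When discussing a single rational direction, we may apply an automorphism of $\Z^2$ and assume that it is $e_2=(0,1)$. We write $\H=\H_{e_2}=\{y<0\}$.

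Suppose that $e_2$ and the directions just to its left are stable. Then every rule contains a site with $y>0$, or with $y=0$ and $x<0$. Following such sites backwards in time, we see that for every set $B$,
\begin{equation}\label{eq:back}
(x,y)\in[\H\cup B]\setminus\H\ \Longrightarrow\ \exists\,(x',y')\in B:\ y'\ge y,\ \ x'\le x+R(y'-y).
\end{equation}

Call a rational stable direction $u$ \emph{firm} if no set of fewer than $\alpha$ sites spreads along it. A \emph{helping set} for $\ell_u$ is then a set of $\alpha$ sites that spreads along $u$. Helping sets for parallel lattice lines are defined by translation, and a line is \emph{occupied} by $B$ if $B$ contains a helping set for it.

By~\eqref{eq:back} and its mirror image, nothing spreads along a rational direction in the interior of a stable arc. So every direction of difficulty greater than $\alpha$ is a limit of firm directions with no helping sets, and every open semicircle contains a firm direction. In particular, there is a bounded polygon $P_0$ with firm outer normals. Its homothetic copies are closed, so $\diam[Z]=O(\diam Z)$ for finite $Z$.

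\begin{lemma}\label{lem:small}
For each firm $u$ there is an $r_0$ such that the following holds. Every helping set for $\ell_u$ has diameter at most $r_0$ and lies within distance $r_0$ of $\ell_u$. If $|Z|\le\alpha$ and $Z$ is not a helping set, then $[\H_u\cup Z]\setminus\H_u$ lies within distance $r_0$ of $Z$.
\end{lemma}

\begin{proof}
Use induction on $|Z|$. If $Z$ splits into two distant parts, then the closure is the union of the closures for the two parts. Otherwise $Z$ has bounded diameter. If it is far outside $\H_u$, the closure is $\H_u\cup[Z]$. The remaining sets not contained in $\H_u$ are finite in number, up to translation along $\ell_u$.
\end{proof}

Suppose that $e_2$ is stable. A finite set $Z$ \emph{raises $m$ rows} if $[\H\cup Z]\supset[x,\infty)\times[0,m)$ for some $x$.

\begin{definition}
A \emph{scheme of height $m\ge1$} is a sequence $Z_1,\dots,Z_k$ of finite subsets of $\Z^2\setminus\H$ such that, for some integer $q\ge1$, the set $\bigcup_i\big(Z_i+(qj_i,0)\big)$ raises $m$ rows for all integers $j_1\le\dots\le j_k$.
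\end{definition}

\begin{lemma}\label{lem:pump}
\begin{enumerate}
\item[$(a)$] For each $t$ there is a $G=G(t)$ with the following property. Let $Z\subset\Z\times[0,t)$ raise $m$ rows, and split it into \emph{blocks} at every gap of at least $G$ empty columns. Then the blocks form a scheme of height $m$.
\item[$(b)$] Fix a scheme of height $m$. For every interval $I$ of sufficiently large length $w$ there is an increasing event, depending on the sites of $I\times[0,O(1)]$ and of probability at least
\[
\prod_{i=1}^k\Big(1-\exp\big(-\Omega(wp^{|Z_i|})\big)\Big),
\]
on which these sites of $A$ and $I\times[-R,0)$ together infect $J\times[0,m)$, for some interval $J\subset I$ of length $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider initial sets in $\Z\times[-R,t)$, and allow only sites in the rows $[0,t)$ to become infected. Take a run of $j\ge2R$ columns on which the initial set agrees with $\H$. Let $F_j$ be the map that sends the states of the $R$ columns on either side of the run to the resulting final states of its first and last $R$ columns. The run affects the rest of the strip only through $F_j$. There are finitely many such maps, and $F_j$ determines $F_{j+1}$. Hence there is a $G$ with $F_{j+G}=F_j$ for all $j\ge G$. Lengthening a run of at least $G$ columns by a multiple of $G$ therefore does not change the outcome outside the run. This proves $(a)$.

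For $(b)$, place translates of the $Z_i$ at least $G$ columns apart so that they raise $m$ rows. They infect an $R\times m$ rectangle to their right using a finite part of $\H$. This remains true if the gaps, and this part of $\H$, are lengthened by multiples of $G$. So divide $I$ into $2k+1$ equal parts, and ask for a translate of $Z_i$ above the $2i$th part, in the appropriate residue class modulo $G$.
\end{proof}

A convex polygon is \emph{regular} if it has one side for each outer normal in $\Q$, and each side lies on a lattice line and is longer than a suitable large constant. To \emph{push} a side is to move it out to the next lattice line. This lengthens the two neighbouring sides, and changes each length by $O(1)$. The next lemma is essentially from~\cite{BSU,BDMS}.

\begin{lemma}\label{lem:push}
Let $D$ be an infected regular polygon, let $u\in\Q$ have $\alpha(u)\le\alpha$, and let the $u$-side have sufficiently large length $w$. The polygon obtained by pushing this side becomes infected in each of the following cases:
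\begin{enumerate}
\item[$(a)$] $R$ consecutive sites of the new side, away from its ends, are infected;
\item[$(b)$] $\alpha(u)=\alpha$, and $A$ contains a helping set for the new side, away from its ends;
\item[$(c)$] a certain increasing event of probability $\big(1-\exp(-\Omega(wp^{\alpha(u)}))\big)^{O(1)}$ occurs.
\end{enumerate}
Here `away' means at a distance larger than a suitable constant.
\end{lemma}

\begin{proof}
Let $v$ be a neighbour of $u$ in $\Q$. The arc between them is unstable, so some rule lies in $\{\langle z,u\rangle\le0\}\cap\{\langle z,v\rangle\le0\}$. This rule carries the infection along the new side, one site at a time, to its corner with the $v$-side. This proves $(a)$. Part $(b)$ follows by voracity, since there are finitely many helping sets up to translation.

Part $(c)$ is immediate from $(a)$ if $u$ is unstable. Otherwise take $u=e_2$ and a set $Z$ of $\alpha(u)$ sites that spreads. After lowering $Z$ and reflecting the plane if necessary, it infects infinitely many sites in the right half of row $0$. To the right of $Z$, any $R$ consecutive columns of the closure determine the next one. So the closure is eventually periodic, with period $q$ say. Then $q$ consecutive horizontal translates of $Z$ form a scheme of height $1$, and we apply Lemma~\ref{lem:pump}$(b)$.
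\end{proof}

Call a side \emph{short} if its length is less than $N\sqrt p$. By the last argument and a union bound, there is an increasing event $\E$ of probability $1-o(1)$ on which every side of difficulty less than $\alpha$ that is not short can be pushed, anywhere in a given box of side $p^{-O(1)}$. All events in this section are increasing, and we multiply their probabilities using Harris's inequality.

\subsection{Unbalanced families}\label{sec:upperunbal}

For unbalanced $\U$ we always assume that $u^*=e_2$ and that $\alpha(u)\le\alpha$ on the right open semicircle. The directions just to the right of $e_2$ are then unstable, so there is a rule
\begin{equation}\label{eq:X0}
X_0\subset\H\cup\{(x,0):x<0\}.
\end{equation}

We first describe horizontal growth. For a direction $v$ of difficulty $\alpha$, let $\kappa(v)$ be the number of helping sets for $\ell_v$ per unit of height. By the Harris and Janson inequalities,
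\begin{equation}\label{eq:kappa}
\P_p\big(\ell_v\text{ is not occupied by the sites of $A$ in $cNL$ given consecutive rows}\big)=p^{\kappa(v)c+o(1)}.
\end{equation}
Consider the left or the right open semicircle. If it contains a direction of difficulty greater than $\alpha$, its \emph{exponent} is $0$. Otherwise, let $v_1,\dots,v_k$ be its directions of difficulty $\alpha$, and put $\kappa_i=\kappa(v_i)$, $\kappa_*=\min_i\kappa_i$ and $\bar\kappa=(\sum_i1/\kappa_i)^{-1}$. Its exponent at $c\ge0$ is then
\begin{equation}\label{eq:chi}
\max\big\{\bar\kappa c,\ \alpha+\kappa_*(c-\alpha/\bar\kappa)\big\}.
\end{equation}
Let $\chi(c)$ be the larger of the exponents of the two semicircles. It is piecewise linear, with positive slopes.

For vertical growth, set
\[
\varphi^+(\xi):=\inf\ \frac1m\sum_{i=1}^k\big(|Z_i|-\xi\big)_+,
\]
where the infimum is over all schemes and $m$ denotes the height. Define $\varphi^-$ in the same way after the reflection $y\mapsto-y$. These functions are non-increasing. Since $R$ consecutive sites raise one row, $\varphi^\pm(\xi)\le(R-\xi)_+$. Let $\xi^\pm(c)=\chi(c)$ if $\pm e_2$ has drift, and $\xi^\pm(c)=\chi(c)+\alpha$ if not. Finally, define
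\begin{equation}\label{eq:lambdaunbal}
\psi(c):=\min\big\{\varphi^+(\xi^+(c)),\,\varphi^-(\xi^-(c))\big\}\qquad\text{and}\qquad\lambda:=\int_0^\infty\psi(c)\,dc.
\end{equation}

\begin{lemma}\label{lem:travel}
Let $c>2\eps>0$. Suppose that a rectangle of height $h=cNL$ is infected, and that its width is a large constant times $h$. With probability at least $e^{-N}$, it goes on to infect a rectangle of height $h$ and width $w=Np^{-\chi(c-2\eps)}$, in a prescribed position.
\end{lemma}

\begin{proof}
Suppose that the right semicircle attains $\chi(c-2\eps)$; the other case is the same. Inscribe a regular polygon of full height in the rectangle, and assume $\E$. Push the right-facing sides that are not short for as long as Lemma~\ref{lem:push} allows, stopping if the width reaches $2w$. In that case we are done.

Divide the rows into a large constant number of equal bands. Suppose that we get stuck. Then there are lines with normals $v_1,\dots,v_k$, all passing through a window of width $O(h)$, and disjoint intervals of bands of heights $c_iNL$, such that $\sum_ic_i\ge c-\eps$ and the $i$th line is not occupied in the $i$th interval. We exclude this in one of two ways.

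If $\bar\kappa(c-2\eps)\le\alpha$, note that $\kappa_ic_i\ge\bar\kappa(c-\eps)$ for some $i$. There are $O(w)$ pairs of a line and an interval satisfying this inequality. By~\eqref{eq:kappa}, all of them are occupied with probability at least $\exp(-wp^{\bar\kappa(c-\eps)-o(1)})=e^{-o(N)}$.

Otherwise, note that disjoint bands are independent. So the probability that a given window contains such a system of lines is at most
\[
O(1)\max_{(c_i)}\prod_i\min\big\{1,hp^{\kappa_ic_i-o(1)}\big\}\le p^{\kappa_*(c-\eps-\alpha/\bar\kappa)-o(1)}.
\]
There are $O(w/h)$ windows to consider, so again we succeed with probability $e^{-o(N)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper} for unbalanced families]
Some rule lies in an open half-plane, so a rectangle is infected by its boundary layer of thickness $R$. Thus we obtain a rectangle of height $3\eps NL$, as in Lemma~\ref{lem:travel}, with probability $e^{-O(\eps\Phi)}$.

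Suppose that we have reached height $j\eps NL$, where $j\ge3$, and put $c=(j-2)\eps$. By Lemma~\ref{lem:travel} we may extend the rectangle to width $w=Np^{-\chi(c)}$. Suppose that $\psi(c)=\varphi^+(\xi^+(c))$; otherwise we grow downwards. Choose a scheme, of height $m$ say, that is within $\eps$ of this infimum. Apply Lemma~\ref{lem:pump}$(b)$ to it $\eps NL/m$ times, each time $m$ rows higher. By~\eqref{eq:X0}, each new group of rows extends to within $O(1)$ of the right end of the previous group.

If $e_2$ has no drift, then the new rows also extend to the left, and we use an interval of length $w/2$ each time. If it has drift, we use disjoint intervals of length $p^{-\chi(c)+o(1)}$, ordered from left to right in the left half of the rectangle. In either case we obtain a rectangle of height $(j+1)\eps NL$ and width at least $w/3$, with probability at least $\exp\big(-(\psi(c)+2\eps)\eps\Phi\big)$.

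After $O(1/\eps)$ stages the width exceeds $p^{-3\beta}$. Since $\psi$ is non-increasing, the probability of getting this far is at least $e^{-(\lambda+O(\eps))\Phi}$. We now add $p^{-\beta}$ rows in the same way, each by means of $R$ consecutive sites. This succeeds with probability $1-o(1)$.
\end{proof}

\subsection{Balanced families}\label{sec:upperbal}

Let $\T=\{u\in\Q:\alpha(u)\ge\alpha\}$ and $\V=\{u\in\Q:\alpha(u)=\alpha\}$, and call the directions of $\T\setminus\V$ \emph{frozen}. Every open semicircle meets $\T$. For $a\in\R^\T$, let
\[
P(a):=\{z\in\R^2:\langle z,u\rangle\le a_u\text{ for all }u\in\T\}.
\]
The \emph{support vector} of a non-empty compact set $Y$ is $(\max_{z\in Y}\langle z,u\rangle)_{u\in\T}$. These vectors form a convex cone $\K$, closed under the coordinatewise maximum $\vee$. On $\K$, the length $\len_u(a)$ of the $u$-side of $P(a)$ is linear in $a$. So is the perimeter $|a|$, and its coefficients are positive. We write $\one$ for the support vector of the unit disc.

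We use the traversability functions of~\cite{Hol,DH}. Let $u\in\V$ and $w>0$, and consider the probability that $t$ consecutive lines with normal $u$ are occupied by the sites of $A$ in a strip of width $wN$ parallel to $u$. By Poisson approximation, it has a limit $\pi_u(w,t)$ as $p\to0$. By Harris's inequality, $\pi_u$ is supermultiplicative in $t$. So, writing $d_u$ for the spacing of the lines, we may define
\[
g_u(w):=\lim_{t\to\infty}\frac{-\log\pi_u(w,t)}{td_u}=\inf_t\frac{-\log\pi_u(w,t)}{td_u}.
\]
This function is non-increasing. It is positive, since distant lines are independent, and it is integrable, since $\pi_u(w,1)=1-e^{-\Theta(w)}$.

A \emph{move} is a pair $a\le b$ in $\K$ whose frozen coordinates agree. Its \emph{$\eps$-cost} is
\[
\sum_{u\in\V}(b_u-a_u)\,g_u\big(\eps+\min\{\len_u(a),\len_u(b)\}\big).
\]
Let $\lambda(\eps,M)$ be the infimum of the total $\eps$-cost of a sequence of moves from $0$ to a vector of perimeter at least $M$, and set
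\begin{equation}\label{eq:lambdabal}
\lambda:=\sup_{\eps,M>0}\lambda(\eps,M).
\end{equation}

There is always a way to grow indefinitely. If there are frozen directions, the shortest closed arc containing them has length less than $\pi$. Consider the cone of points $z$ with $\langle z,u\rangle\le0$ for all $u$ in this arc. Inscribe a unit disc in it, and let $P_1$ be the convex hull of this disc and the origin. (If the cone is a half-plane, let the disc touch the origin. If nothing is frozen, let $P_1$ be the unit disc.) In each direction, the support function of $P_1$ is either zero or equal to that of the disc, and it is zero in frozen directions. So when $s$ increases, the polygon circumscribed about $sP_1$, with normals in $\T$ or in $\Q$, advances only along sides of difficulty at most $\alpha$ and length $\Omega(s)$. In particular, $\lambda<\infty$.

\begin{proof}[Proof of Proposition~\ref{prop:upper} for balanced families]
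Let $r$ be large in terms of $\eps$, and let $M$ be large in terms of $r$. We grow in four stages.

First, start from a regular polygon of bounded size contained in $A$, and add to it the polygons circumscribed about $sP_1$, until it contains a disc of radius $C\eps N$, where $C$ is a large constant. By Lemma~\ref{lem:push}$(c)$, this has probability at least $\exp(-O(\eps\log(1/\eps))N)$.

Second, take a sequence of moves from $0$ to perimeter at least $M$, of $\eps$-cost at most $\lambda+\eps$. Subdivide each move linearly into very small moves. We follow the polygons $P(N(a+C'\eps\one))$, where $a$ runs through this sequence and $C'$ is chosen so that $\len_u(C'\one)\ge3$ for all $u$. In each small move, we push the sides in $\V$ one after another. Using $\E$, we keep the sides of difficulty less than $\alpha$ short, so the regular polygon stays within $o(N)$ of the circumscribed polygon with normals in $\T$. During a small move from $a$, the $u$-side therefore covers a fixed strip of width $(\len_u(a)+\eps)N$, with room to spare. By Lemma~\ref{lem:push}$(b)$, this stage has probability at least $e^{-(\lambda+2\eps)N}$.

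Third, we make the polygon fat. Its diameter $d$ is $\Omega(MN)$. Suppose that it lies between two parallel lines at distance less than $rN$. One of their two normals, $v$ say, lies in a closed semicircle of difficulty at most $\alpha$. All directions within some fixed angle of this semicircle also have difficulty at most $\alpha$. Sides whose normals are not within this angle of $\pm v$ have length $O(rN)$. Hence some side of difficulty at most $\alpha$ has length $\Omega(d)$, and we push it. Each such push adds $\Omega(d)$ to the area and $O(1)$ to the diameter, so we stop after $O(rN)$ pushes. This has probability at least $e^{-\eps N}$, and the polygon now contains a disc of radius $rN/3$.

Finally, follow the polygons about $sP_1$ again, from $s=\Omega(rN)$ to $s=O(p^{-\beta})$. This has probability at least $\exp(-O(e^{-\Omega(r)})N)\ge e^{-\eps N}$. As $\eps$ was arbitrary, the proposition follows.
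\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
Choose $p$ so that $2\log n=(\lambda+2\eps)\Phi$. The torus contains $n^2p^{O(1)}$ disjoint boxes as in Proposition~\ref{prop:upper}, so with high probability a square of side $p^{-\beta}$ is infected. Also with high probability, every lattice segment of length $\Omega(p^{-\beta})$ with normal in $\Q$ contains $R$ consecutive sites of $A$.

If $\U$ is balanced, Lemma~\ref{lem:push}$(a)$ now lets us follow $sP_1$ until the torus is covered. If $\U$ is unbalanced, we push to the right until a horizontal band around the torus is infected, and then infect the remaining rows one at a time using~\eqref{eq:X0}. Solving for $p$ gives the upper bounds. Together with Theorem~\ref{thm:BDMS}, they show that $\lambda>0$.
\end{proof}

\section{Spanning, covering, and barriers}\label{sec:tools}

A finite set $Z$ is \emph{spanning} if $[Z]$ is connected. The \emph{size} of $Z$, and of $[Z]$, is then $\lceil\diam[Z]\rceil$. For finite $B$, each component $Y$ of $[B]$ is the closure of the spanning set $B\cap Y$.

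We recall the spanning algorithm of~\cite{AL,BDMS}. Start from the singletons of $Z$, and repeatedly unite two sets whose closures meet or are adjacent. All sets formed are spanning, and if $Z$ is spanning then we end with $Z$. So a spanning set with at least two sites is the disjoint union of two spanning sets whose closures meet or are adjacent. The maximum size grows by at most a constant factor in each step. Hence there is a constant $C_1$ such that
\begin{equation}\label{eq:AL}
\text{a spanning set of size at least $d\ge1$ has a spanning subset of size in $[d,C_1d]$.}
\end{equation}
The lower bounds will follow from the next statement.

\begin{prop}\label{prop:lower}
For every $\eps>0$ there is a $d=p^{-O(1)}$ such that, with probability at least $1-e^{-(\lambda-\eps)\Phi}$, the origin lies in no spanning subset of $A$ of size in $[d,C_1d]$.
\end{prop}

The next two lemmas are variants of the covering argument of~\cite{BDMS}.

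\begin{lemma}\label{lem:barrier}
Given finitely many firm directions, there is an $r$ such that the following holds for all $k_0\ge r$. Let $P$ be an intersection of open half-planes bounded by lattice lines with these outer normals, and let $B$ be finite. Suppose that within distance $3k_0$ of the boundary of $P$ there is
\begin{enumerate}
\item[(i)] no site of a component of $[B]$ of size at least $k_0$;
\item[(ii)] no set of $\alpha+1$ sites of $B$ with diameter at most $r$;
\item[(iii)] no subset of $B$ that is a helping set for one of the bounding lines.
\end{enumerate}
Then $[P\cup B]\setminus[B]$ lies within distance $r$ of $P$, and so does every component of $[P\cup B]$ that meets $P$.
\end{lemma}

\begin{proof}
We may replace $B$ by $B\setminus P$. Take $r_0$ from Lemma~\ref{lem:small}, and divide $B$ into \emph{groups} by linking sites at distance at most $2r_0+2R$. Let $r$ be a large multiple of $\alpha(r_0+R)$. By (ii) and (iii), a group $Z$ that comes within $2k_0$ of $P$ has at most $\alpha$ sites and is not a helping set. Applying Lemma~\ref{lem:small} to each half-plane, we see that $[P\cup Z]\setminus P$ lies within $r_0$ of $Z$. So the union $Y$ of $P$ and these sets $[P\cup Z]$ is closed, and its components meeting $P$ lie within $r/2$ of $P$.

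By (i), the sites of $[B]$ within distance $r$ of $P$ belong to $Y$. The sites of $Y$ at distance more than $r/2$ from $P$ belong to $[B]$. Hence $Y\cup[B]$ agrees with a closed set near every site, so it is closed. The lemma follows.
\end{proof}

An \emph{$\alpha$-cluster} is a set of $\alpha$ sites with diameter at most a suitable large constant.

\begin{lemma}\label{lem:cover}
Let $H$ be empty or a half-plane with a given firm normal. Suppose that the finite set $B$ does not contain $k$ disjoint $\alpha$-clusters. Then there are discs of total diameter $O(k)$ such that each component of $[H\cup B]$ has diameter $O(1)$, or lies in one of the discs, or lies within distance $O(k)$ of $H$. In particular, every component of $[B]$ has diameter $O(|B|)$.
\end{lemma}

\begin{proof}
Form groups as above. The groups with at least $\alpha$ sites contain $O(k)$ sites in total. Cover each of these sites by a copy of $P_0$. Whenever two polygons are within a large constant distance $r$, replace them by the smallest homothetic copy of $P_0$ containing both. Whenever a polygon is within distance $r$ of the half-plane, advance the half-plane to absorb it. Each operation adds $O(1)$ to the sum of the diameters and the advance, and there are $O(k)$ operations.

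At the end, each remaining group has fewer than $\alpha$ sites and is near at most one of the regions. As in the previous proof, we get a closed set by adding sites within $r_0$ of these groups. Each of its components lies within $O(1)$ of one region or one group.
\end{proof}

From now on we work in boxes of side $p^{-O(1)}$, and $k_0$ is a constant that is sufficiently large in terms of the exponent. A component or spanning set is \emph{large} if its size is at least $k_0$.

\begin{lemma}\label{lem:sparse}
There are constants $\theta_0,c_0>0$, depending only on $\U$, such that the following hold in any such box.
\begin{enumerate}
\item[$(a)$] Let $d\le\theta_0N$. The probability that $A$ contains disjoint large spanning sets, each of size at most $d$ and of total size at least $T>0$, is at most $(d/N)^{c_0T}$.
\item[$(b)$] Let $k_0\le T\le\theta_0N/C_1$. The probability that, for some $B\subset A$, the large components of $[B]$ have total size at least $T$ is at most $(C_1T/N)^{c_0T}$.
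\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cover}, a spanning set of size $j\ge k_0$ contains $\Omega(j)$ disjoint $\alpha$-clusters in a box of side $j$. For $j\le\theta_0N$, the probability that there is such a set is therefore at most
\[
p^{-O(1)}\big(O(j/N)\big)^{\Omega(j)}\le4^{-j}(j/N)^{c_0j}.
\]
Apply the BK inequality and sum over the sequences of sizes to obtain $(a)$. Part $(b)$ follows from $(a)$, with $d=C_1T$, and~\eqref{eq:AL}.
\end{proof}

Finally, we will need to add sites to $A$ at a controlled price. If $E$ is an event depending on a box of side $p^{-O(1)}$, then
\begin{equation}\label{eq:energy}
\P_p\big(A\cup S\in E\text{ for some $S$ with }|S|\le k\big)\le p^{-O(k)}\,\P_p(E).
\end{equation}
Indeed, there are $p^{-O(k)}$ choices of $S$, and each contributes at most $p^{-k}\P_p(E)$.

\section{Crossings}\label{sec:crossings}

In this section and the next, $\U$ is unbalanced. Fix $\zeta>0$ and $0<\delta<1$, and set
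\[
h:=\lfloor p^\delta N\rfloor\qquad\text{and}\qquad W:=p^{-\zeta}N.
\]
A \emph{lane} is a rectangle $\Lambda$ with $h$ rows and at most $W$ columns. As in~\cite{DE}, we infect the two half-planes above and below it. We also infect $A\cap\Lambda$, and allow only sites of $\Lambda$ to change state. Let $X\subset\Lambda$ be the set of its eventually infected sites. A \emph{crossing} is a path in $X$ from the bottom $R$ rows to the top $R$ rows. The lane is \emph{open} if no set of at most $N$ sites meets every crossing.

Put $\xi^\pm=\zeta+2\delta$ if $\pm e_2$ has drift, and $\xi^\pm=\zeta+\alpha$ if not. Let $\psi_*:=\min_\pm\varphi^\pm(\xi^\pm)$, and note that $\psi_*\le R$.

\begin{prop}\label{prop:lane}
If $\psi_*>0$, then
\[
\P_p(\Lambda\text{ is open})\le p^{(\psi_*-o(1))h}\qquad\text{and}\qquad\P_p(\Lambda\text{ has a crossing})\le e^{-h}.
\]
\end{prop}

Fix a small $\eps>0$. Choose integers $b,K',\rho,s,t$ in this order, each sufficiently large in terms of $\eps$ and the previous ones, and put
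\[
K:=2(2b+1)^2K'\qquad\text{and}\qquad\omega:=100b\rho.
\]
In this section implicit constants depend only on $\U$, $\zeta$ and $\delta$, except that those in $O_t(\cdot)$ may depend on all of these parameters. We assume that $A\subset\Lambda$.

\subsection{Thick cells}

Tile the plane by $\rho\times\rho$ \emph{cells}. For a cell $Q$, let $3Q$ and $Q^+$ be the concentric squares of sides $3\rho$ and $(2b+1)\rho$. Note that $\diam Q^+\le\omega/20$. The cell is \emph{interior} if $Q^+$ is at distance more than $R$ from both half-planes.

Build $X$ one site at a time, adding first the sites of $A$, and then the other sites in an order in which they can be infected. Let $X_\tau$ be the set of the first $\tau$ sites. For an interior cell $Q$, let $\mu_\tau(Q)$ be the maximum number of disjoint paths in $X_\tau\cap Q^+$ from $3Q$ to the sites adjacent to the complement of $Q^+$. It is non-decreasing in $\tau$, and grows by at most $1$ in each step.

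\begin{lemma}\label{lem:prepay}
With probability at least $1-p^{Rh}$, there is a set $A'$ with $A\subset A'\subset\Lambda$ and $|A'\setminus A|\le\eps^2h$ such that, for every interior cell $Q$ and every $\tau$,
\begin{equation}\label{eq:local}
\mu_\tau(Q)\le K\quad\Longrightarrow\quad X_\tau\cap Q\subset[A'\cap Q^+].
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau$ be the last time at which $\mu_\tau(Q)\le K$. By Menger's theorem, some set $S_Q\subset X_\tau\cap Q^+$ of at most $K$ sites meets all the paths in question. Consider the sites of $X_\tau$ that can be reached from $3Q$ while avoiding $S_Q$. Each of them is in $A$, or was infected by other such sites and sites of $S_Q$. Hence
\[
X_\tau\cap3Q\subset[(A\cap Q^+)\cup S_Q].
\]
Call $Q$ \emph{heavy} if $|A\cap Q^+|\ge\sqrt\rho$. Form $A'$ by adding $S_Q$ to $A$ for every heavy $Q$, so that~\eqref{eq:local} holds for heavy cells. If $Q$ is not heavy, then by Lemma~\ref{lem:cover} the components of $X_\tau\cap3Q$ have diameter $O(\sqrt\rho+K)<\rho/2$. So the components of $X_\tau$ that meet $Q$ lie in $3Q$, and are infected by their own sites of $A$.

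The probability that there are $k$ heavy cells with disjoint squares $Q^+$ is at most $p^{k\sqrt\rho/2}$. So with the required probability there are $O(b^2h/\sqrt\rho)$ heavy cells, and $|A'\setminus A|=O(Kb^2h/\sqrt\rho)\le\eps^2h$.
\end{proof}

An interior cell becomes \emph{thick} when $\mu_\tau(Q)$ reaches $K$. At that time, take $K$ disjoint paths as in the definition. While some cell meets at least one but fewer than $K'$ of the remaining paths, discard those paths. Each cell of $Q^+$ is used at most once, so at least $K/2$ paths survive. Let $\Sigma(Q)$ be the union of $3Q$ and the cells that meet surviving paths. It is a connected union of cells in $Q^+$, where cells that touch at a corner count as connected. Moreover,
\begin{equation}\label{eq:bundle}
\parbox{0.84\textwidth}{every cell of $\Sigma(Q)$ is within distance $5\rho$ of each of $K'$ disjoint paths in $X_\tau\cap\Sigma(Q)$, whose diameters lie between $b\rho/2$ and $\omega$.}
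\end{equation}

\subsection{Ladders}

We handle drift by measuring height from a slightly tilted line. This is related to the use of nearby stable directions in~\cite{BDMS}, and takes the place of the curved droplets of~\cite{Duarte}.

Choose firm directions $v^l$ and $v^r$ in the left and right open semicircles. Let $\sigma^\pm=h/(WL)$ if $\pm e_2$ has drift, and $\sigma^\pm=0$ if not. For $z=(x,y)$, define
\[
f^l(z)=\langle z,v^l\rangle,\qquad f^r(z)=\langle z,v^r\rangle,\qquad f^\pm(z)=\pm y+\sigma^\pm f^l(z).
\]
If $\sigma^+>0$, then the level lines of $f^+$ rise to the right, by $O(h/L)$ over the whole lane. Similarly, those of $f^-$ fall if $\sigma^->0$.

\begin{definition}
Let $i\in\{+,-,l,r\}$. A set $Z\subset\Lambda$ is an \emph{$i$-ladder of height $m$} if there are $a\in\R$ and distinct cells $Q_1,\dots,Q_k$, each touching the next, such that:
\begin{enumerate}
\item $a<f^i\le a+m$ on $Z$;
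\item $f^i\ge a+m-2\omega$ on $Q_1$, and $f^i\le a+\omega$ somewhere on $Q_k$;
\item every $Q_j$ is within distance $5\rho$ of each of $K'$ disjoint paths in $\Lambda\cap[\{f^i\le a\}\cup Z]$, whose diameters lie between $b\rho/2$ and $\omega$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:horizontal}
Let $i\in\{l,r\}$ and $s\le m\le7t$. The probability that $A$ contains an $i$-ladder of height $m$ is at most $p^{\Omega(m)}$.
\end{lemma}

\begin{proof}
Suppose that the ladder does not contain $k$ disjoint $\alpha$-clusters, and apply Lemma~\ref{lem:cover} with $H=\{f^i\le a\}$. Each of the cells is within $O(k+\rho)$ of $H$, or within $5\rho$ of one of the discs of diameter at least $b\rho/2$. Hence $m=O(k+\omega)$. So the ladder contains $\Omega(m)$ disjoint $\alpha$-clusters. They lie in one of $p^{-O(1)}$ regions, each with $O_t(h)$ sites. The probability of this is at most $p^{-O(1)}\big(O_t(h/N)\big)^{\Omega(m)}\le p^{\Omega(m)}$.
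\end{proof}

For vertical ladders we need to know that, when there is drift, influence does not travel far to the left. This is our only use of voracity in a direction with drift.

\begin{lemma}\label{lem:oneway}
Suppose that $e_2$ has drift. For each $m$ there is a $G'$ such that the following holds. If $Z\subset(-\infty,0]\times[0,m)$ is finite and $B\subset\{x\ge G',\ y\le m+x/(2R)\}$, then $[\H\cup Z\cup B]$ and $[\H\cup Z]$ agree on $\{x\le0\}$.
\end{lemma}

\begin{proof}
Let $Y=[\H\cup Z]$, let $g\ge0$ be the largest number of rows that $Z$ raises, and put $H=\{y<g\}$. We claim that $Y\setminus H$ is finite. Let $Z'$ be the part of $Y\setminus H$ in $R$ consecutive columns far to the right. Beyond these columns, $Y$ is contained in $[H\cup Z']$. By~\eqref{eq:back}, the set $[H\cup Z']\setminus H$ extends at most $Rm$ columns to the left of $Z'$. Its infection therefore uses only sites of $H$ that belong to $Y$, so it is contained in $Y$. If it were infinite, voracity would give a right half-line of $Y$ in row $g$. This contradicts the choice of $g$, and proves the claim.

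The set $Y\cap\{x>0\}$ is determined by the preceding $R$ columns, so there are finitely many possibilities for it. Hence $Y$ agrees with $H$ on $\{x\ge x_0\}$, for some $x_0>0$ depending only on $m$. By~\eqref{eq:back}, the set $Y'=[H\cup B]$ agrees with $H$ on $\{x<G'/2-Rm\}$. If $G'$ is large, then $Y\cup(Y'\cap\{x\ge x_0\})$ is closed, and the lemma follows.
\end{proof}

The next lemma is the key step, and is the only place where we use linear perimeter.

\begin{lemma}\label{lem:vertical}
Let $i\in\{+,-\}$ and $m\le7t$. The probability that $A$ contains an $i$-ladder of height $m$ is at most $p^{(\psi_*-\eps)m-O(\omega)}$.
\end{lemma}

\begin{proof}
We may assume that $i=+$ and $m\ge10\omega$. Write $\xi=\xi^+$, and let $Z$ be the ladder. Translate so that $Q_1$ meets the column $x=0$, and the line $f^+=a$ crosses this column at a height in $[-2,-1)$. There are $p^{-O(1)}$ possible translations. Within distance $O_t(1)$ of the origin, and everywhere to its left, $\{f^+\le a\}$ is contained in $\H$ and $Z$ lies below height $m$.

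We may assume that $Z$ has fewer than $2Rm$ sites within distance $O_t(1)$ of the origin, since the alternative has probability at most $p^{2Rm-O(1)}$. Let $\Gamma$ be a large constant depending only on $\U$, and put
\[
\Pi:=[-\Gamma m,\Gamma m]\times[-R,m].
\]

\emph{Step 1: removing the tilt.} We find $Z_1\subset Z$, lying in the rows $[0,m)$ and in $p^{-\xi}$ consecutive columns, such that
\begin{equation}\label{eq:untilt}
[\{f^+\le a\}\cup Z]\cap\Pi\subset[\H\cup Z_1].
\end{equation}
Without drift, take $Z_1=Z\setminus\H$. With drift, our assumption gives $G'$ consecutive columns free of $Z$, to the right of $\Pi$ and within distance $O_t(1)$ of it. Let $Z_1$ be the part of $Z\setminus\H$ to their left. Then~\eqref{eq:untilt} follows from Lemma~\ref{lem:oneway}. Since $y\ge0$ and $f^+\le a+m$ on $Z_1$, this set lies in $O_t(1/\sigma^+)\le p^{-\xi}$ consecutive columns.

\emph{Step 2: thickening.} Let $Y$ be the closure of the union of $\H\cap\Pi$, of $Z_1\cap\Pi$, and of the sites of $[\H\cup Z_1]$ in the first and last $R$ columns of $\Pi$. Then $Y\subset[\H\cup Z_1]$, and these two sets agree on $\Pi$.

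Call a site of a set \emph{deep} if all sites adjacent to it are in the set, and \emph{shallow} otherwise. Any site can be made deep by adding $O(1)$ sites. Since $Y$ is the closure of $O(\Gamma m)$ sites and $\U$ has linear perimeter, $Y$ has $O(\Gamma m)$ shallow sites. We will find a set $E$ with
\begin{equation}\label{eq:E}
|E|\le\frac{\eps m}{1+\xi}+O(\omega)
\end{equation}
such that $Y\cup E$ contains a path of deep sites from $\H$ to height at least $m':=m-5\omega$.

Stop the sequence $Q_1,Q_2,\dots$ at the first cell that is within $2\omega$ of $\H$, or at horizontal distance at least $\Gamma m/2$ from the origin. By~\eqref{eq:untilt}, the paths associated with the retained cells lie in $Y$. For each of these cells choose, among its $K'$ paths, one with the fewest shallow sites. Every site is within $2\omega$ of only $O(b^2)$ cells. So the chosen paths contain $O(b^2\Gamma m/K')$ shallow sites in total. Make all of these deep.

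The enlarged set still has $O(\Gamma m)$ shallow sites. A component of its deep sites of diameter $d$ is adjacent to $\Omega(d)$ shallow sites, as we see by looking at its extreme site in each row or column. Each shallow site is adjacent to $O(1)$ components. Hence the chosen paths lie in only $O(\Gamma m/(b\rho))$ components of deep sites. The paths of consecutive cells are within $O(\rho)$ of each other. So we can join these components along a spanning tree, at a cost of $O(\rho)$ new sites for each edge. We obtain a connected set $\gamma$ of deep sites containing all the chosen paths. So far we have added $O(b^2\Gamma m/K'+\Gamma m/b)$ sites, which is at most $\eps m/(1+\xi)$.

If the sequence stopped near $\H$, join $\gamma$ to $\H$ using $O(\omega)$ further sites. Otherwise $\diam\gamma\ge\Gamma m/3$. In this case, no set $S$ of at most $m$ sites separates $\gamma$ from $\H\cap\Pi$ in the enlarged set. For if it did, then $\gamma$ would be infected by $S$, the added sites, $Z_1\cap\Pi$, and the two groups of side columns. These are $O(m)$ sites, with a constant independent of $\Gamma$, contradicting Lemma~\ref{lem:cover}. By Menger's theorem, there are $m$ disjoint paths from $\gamma$ to $\H\cap\Pi$. One of them has $O(\Gamma)$ shallow sites, and we make these deep. This proves~\eqref{eq:E}. All added sites lie below height $8t$.

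\emph{Step 3: the set $Z_1\cup E$ raises $m'$ rows.} Suppose that a site $z$ in the rows $[0,m')$, to the right of the deep path, is not in $[\H\cup Z_1\cup E]$. Then some site of $z+X_0$ is not in it either, where $X_0$ is the rule in~\eqref{eq:X0}. Repeating this gives an infinite path of uninfected sites. It never goes up and never enters $\H$, so eventually it runs to the left along one row. Drawn with straight edges, it must cross the deep path. Then one of its sites is adjacent or equal to a deep site, which is a contradiction.

\emph{Step 4: counting.} Split sets into blocks at gaps of at least $G(8t)$ columns. Define the \emph{weight} of a set to be $\sum_j(|B_j|-\xi)_+$, where the $B_j$ are its blocks. By Step~3 and Lemma~\ref{lem:pump}$(a)$, the set $(Z_1\cup E)\setminus\H$ has weight at least $\psi_*m'$. Deleting a site splits at most one block into two, so it lowers the weight by at most $1+\xi$. By~\eqref{eq:E}, the weight of $Z_1$ is at least $w:=(\psi_*-\eps)m-O(\omega)$.

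By discarding and trimming blocks, we obtain $O_t(1)$ disjoint blocks, each with more than $\xi$ and at most $O_t(1)$ sites, whose total weight is still at least $w$. Each block has $O_t(p^{-\xi})$ possible shapes and positions. So $A$ contains such blocks with probability $O_t(p^w)$. Summing over the translations completes the proof.
\end{proof}

\subsection{The droplet process}

We now show that an open lane contains many disjoint ladders. Fix $A'$ as in Lemma~\ref{lem:prepay}. We work in the vertical strip of points whose horizontal distance from $\Lambda$ is at most $\omega$.

A \emph{droplet} $D$ is specified by four numbers $a^+,a^-,a^l,a^r$. We write $D^d$ for the set of points of the strip with $f^i\le a^i+d$ for all $i$, and identify $D$ with $D^0$. Initially there are two droplets. The \emph{lower front} has only $a^+$ finite, and the \emph{upper front} has only $a^-$ finite. We choose them to contain all non-interior cells of the strip, while reaching only $o(h)$ rows into the lane.

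Droplets change in three ways. We may create a droplet consisting of one point. We may \emph{merge} two droplets, by taking the maximum of each $a^i$; a droplet merged with a front is again called a front. Finally, a droplet may \emph{absorb} a set, by raising each $a^i$ by the least \emph{increment} $m^i\ge0$ needed to contain it.

We treat the thick cells in the order in which they become thick, one in each round. In the round for $Q$ we \emph{mark} the cells of $\Sigma(Q)$. A marked cell is \emph{loose} if it is contained in no droplet. A \emph{pile} is a maximal connected union of loose cells, and it is \emph{attached} to $D$ if it meets $D^\omega$. Between rounds, the following will hold.
\begin{enumerate}
\item[(I1)] The sets $D^{2s}$ are pairwise disjoint.
\item[(I2)] A pile attached to $D$ lies in $D^s$, and an unattached pile has diameter at most $t$.
\end{enumerate}

After the marking, call a pile \emph{new} if it contains a cell of $\Sigma(Q)$. If a new pile is attached to $D$, then $\Sigma(Q)\subset D^{2s}$ by (I2). So there is at most one such droplet, and we call it \emph{current}. In that case every new pile is attached to $D$ and lies in $D^{3t}$.

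If there is no such droplet, then there is at most one new pile, and its diameter is at most $3t$. If its diameter exceeds $t$, we create a current droplet at one of its points and let it absorb the pile. Otherwise the round ends.

Once there is a current droplet $D$, we repeat the following for as long as possible. If (I1) fails for $D$ and another droplet, merge them. If (I1) holds, let $D$ absorb a pile that is attached to it but not contained in $D^s$.

At the end (I1) holds. So does (I2), because only the current droplet changes, and what remains of a pile that loses a cell is attached to the current droplet. We record two further facts. First, an absorbed pile is attached to no other droplet $D'$. Otherwise it would lie in $(D')^s$, contrary to (I1). Second, every increment is at most $7t$. Indeed, the absorbed pile is part of a pile which, just after the marking, either had diameter at most $3t$, or lay in $D_0^{3t}$ for a droplet $D_0$ that is now part of $D$.

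\begin{lemma}\label{lem:witness}
To each increment $m^i>4\omega$ we can assign an $i$-ladder in $A'$ of height $\lfloor m^i\rfloor$. Ladders from different absorptions are disjoint, and so are the two vertical ladders from one absorption.
\end{lemma}

\begin{proof}
Suppose that $D$, with parameters $a^i$, absorbs the pile $\C$ in a round at time $\tau$. Let $Z$ be the set of sites of $A'$ within distance $\omega/10$ of $\C$. A cell outside $\C$ that touches $\C$ is either contained in $D$, or is interior and unmarked. In the second case $\mu_\tau\le K$, so by~\eqref{eq:local} its sites of $X_\tau$ lie in $[Z]$. By induction on time,
\begin{equation}\label{eq:generate}
X_\tau\cap\C\subset[D\cup Z].
\end{equation}

Put $a=a^i+\omega$ and $Z^i=Z\cap\{f^i>a\}$. Take a chain of cells of $\C$ from a cell where $f^i$ is largest towards $D^\omega$, and stop when it first meets $\{f^i\le a+\omega\}$. Each cell of the chain lies in some $\Sigma(Q)$ that has already been marked. No cell of this $\Sigma(Q)$ is in $D$, as it is too far away. None is in another droplet, as $\C$ is attached to no other droplet. Hence $\Sigma(Q)\subset\C$. By~\eqref{eq:bundle} and~\eqref{eq:generate}, $Z^i$ is a ladder of the required height.

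Every site of an earlier ladder is within $\omega/10$ of some present droplet. If such a site is in $Z$, then $\C$ is attached to that droplet, so the droplet is $D$. The site then lies in $D^\omega$, and hence not in $Z^i$.

Finally, suppose that $D$ is not a front, and put $\sigma=\sigma^++\sigma^-$. Then $f^++f^-=\sigma f^l$. Evaluating this at a point of $D$ where $f^l=a^l$ gives $\sigma a^l\le a^++a^-$. So $f^++f^-\le a^++a^-+8\sigma t$ on $Z$, and therefore $Z^+\cap Z^-=\emptyset$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lane}]
Let $V$ be the running total of the vertical increments. For $i\in\{l,r\}$, let $T^i$ be the running total of the increments $m^i$ that exceed $s$. Fix $\theta\in\{1/2,\,1-2\eps\}$ and a large constant $T_0=O(1)$. We \emph{abort} the process if $V\ge\theta h$ or $\max\{T^l,T^r\}\ge T_0h$.

Every absorption has an increment greater than $s$, and the first absorption by a newly created droplet has an increment $\Omega(t)$. So there are $O(h/s)$ absorptions and $O(h/t)$ created droplets, and hence $O(h/t)$ merges.

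\emph{The advance of the fronts.} We have $f^l=-c_1f^r+c_2f^+$, where $c_1>0$ and both coefficients are $O(1)$. Hence
\[
(1-\sigma c_2)f^++f^-+\sigma c_1f^r=0.
\]
Define the \emph{height} of a droplet other than a front to be $(1-\sigma c_2)a^++a^-+\sigma c_1a^r$. This is zero for a point. The height of a front is the total increase in its one finite term.

An absorption raises the total height by at most $m^++m^-+o(1)$. A merge raises it by $O(s)$. To see this, let $z\in D^{2s}\cap\tilde D^{2s}$, where $\tilde D$ is not a front. Then
\[
\max\{a^i,\tilde a^i\}\le a^i+\big(\tilde a^i-f^i(z)+2s\big).
\]
The brackets are non-negative, and their weighted sum is the height of $\tilde D$ plus $O(s)$. The total height is therefore always at most $\theta h+O(sh/t)+o(h)\le(\theta+\eps/2)h$. In particular the two fronts never merge, and some band of $(1-\theta-\eps)h$ rows avoids $D^{2s}$ for both of them.

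\emph{The probability of aborting.} If $V\ge\theta h$, then by Lemma~\ref{lem:witness}, $A'$ contains $O(h/s)$ disjoint vertical ladders of total height at least $\theta h-O(\omega h/s)$. There are $e^{O_t(h)}$ possible sequences of types and heights. By Lemma~\ref{lem:vertical} and the BK inequality, the probability that $A$ itself contains such ladders is at most $p^{(\psi_*\theta-2\eps)h}$. In the same way, Lemma~\ref{lem:horizontal} bounds the probability that $A$ contains the ladders arising from $T^i\ge T_0h$ by $p^{2Rh}$. We pass from $A$ to $A'$ using~\eqref{eq:energy}. Thus, except with probability $p^{(\psi_*\theta-3\eps)h}$, the set $A'$ exists and the process is not aborted.

\emph{The final state.} Suppose that the process is not aborted. Let $F$ be the union of the cells contained in the fronts and the piles attached to them. By (I1), every cell outside $F$ that touches $F$ and meets $\Lambda$ is interior and unmarked. Its sites of $X$ lie in $[A']$, by~\eqref{eq:local}. By induction on time, $X\setminus F\subset[A']$. By (I2), $F$ avoids the band found above. So every crossing traverses the band inside a large component of $[A']$.

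Take $\theta=1-2\eps$. By Lemma~\ref{lem:sparse}$(b)$ and~\eqref{eq:energy}, the large components of $[A']$ have total size at most $T_0h$, except with probability $p^{Rh}$. They then have $O(h)\le N$ sites in the middle $R$ rows of the band, and these sites meet every crossing. Since $\eps$ was arbitrary, this proves the first bound.

Now take $\theta=1/2$. A crossing gives a component of $[A']$ of size at least $h/3$. By the same two results, this has probability at most $p^{\Omega(h)-O(\eps^2h)}$. The second bound follows if $\eps$ is small enough.
\end{proof}

\section{The lower bound for unbalanced families}\label{sec:unbal}

We first show that Lemma~\ref{lem:travel} is essentially best possible.

\begin{lemma}\label{lem:layer}
Let $c,\delta>0$, and let $\Lambda$ be a rectangle of height at most $cNL$ and width $p^{-O(1)}$. With probability at least $1-\exp(-p^{-\delta}N)$, the large components of $[A\cap\Lambda]$ have total size at most $Np^{-\chi(c)-10\delta}$.
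\end{lemma}

\begin{proof}
We work in a horizontal strip of height $cNL$ containing $\Lambda$. This strip is closed. Put $w=Np^{-\chi(c)-4\delta}$, and call a set of $w$ consecutive columns of the strip a \emph{stretch}.

We first find many potential barriers to rightward growth. Suppose that the right semicircle has exponent~\eqref{eq:chi}. Let $\nu=\min\{\bar\kappa c,\alpha\}$. Put $c_i=\nu/\kappa_i$, and then add $c-\nu/\bar\kappa$ to one $c_i$ with $\kappa_i=\kappa_*$. Then $\sum_ic_i=c$, and $\nu+\sum_i(\kappa_ic_i-\nu)$ equals~\eqref{eq:chi}. Draw a convex polygonal curve across the strip, whose sides have outer normals $v_i$ and heights $c_iNL$. A \emph{tube} is the set of sites of the strip within distance $Cp^{-\nu}$ of a horizontal translate of this curve, where $C$ is a large constant.

In a tube, consider $\Omega(p^{-\nu})$ lattice lines parallel to the $i$th side, within distance $p^{-\nu}$ of it and at least $10k_0$ apart. Such a line is \emph{clean} if the sites of $A$ in the tube within distance $4k_0$ of it include no helping set for it, and no $\alpha+1$ sites with diameter at most $r$. Here $r$ is as in Lemma~\ref{lem:barrier}. The line stays in the tube for $(c_i+o(1))NL$ rows. By~\eqref{eq:kappa} and Harris's inequality, it is clean with probability $p^{\kappa_ic_i+o(1)}$, independently of the parallel lines.

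Call the tube \emph{good} if it has a clean line for every $i$. By Harris's inequality, this has probability at least $p^{\sum_i(\kappa_ic_i-\nu)+o(1)}$. The left third of a stretch contains $\Omega(wp^\nu)$ disjoint tubes, and the expected number of good ones is at least $Np^{-4\delta+o(1)}$.

We do the same for leftward growth in the right third. If the left semicircle has exponent $0$, we use straight tubes of constant width, whose normal is firm and has no helping sets. Each of these is good with probability $1-o(1)$. By Chernoff's inequality, with probability at least $1-\exp(-p^{-3\delta}N)$, every stretch meeting $\Lambda$ has at least $p^{-3\delta}N$ disjoint good tubes of each kind.

Let $d=\theta_0N$. By Lemma~\ref{lem:sparse}$(a)$, we may also assume that disjoint large spanning subsets of $A\cap\Lambda$, each of size at most $d$, always have total size at most $p^{-2\delta}N$. Take a maximal family of disjoint spanning subsets of $A\cap\Lambda$ with sizes in $[d/C_1,d]$. It has $O(p^{-2\delta})$ members. Likewise, by~\eqref{eq:AL}, only $O(p^{-2\delta})$ components of $[A\cap\Lambda]$ have size greater than $d$. It remains to show that each of them has width at most $p^{-3\delta}w$.

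A wider component crosses a stretch that avoids the maximal family. Let $B$ be the part of $A\cap\Lambda$ in this stretch. By maximality and~\eqref{eq:AL}, every component of $[B]$ has size at most $d$. So the large components of $[B]$ meet only $O(p^{-2\delta}N)$ of the tubes. Choose a good tube of each kind that they avoid. The clean lines of these tubes bound convex regions $P$ and $P'$, which contain the parts of the strip to the left and to the right of the stretch.

Lemma~\ref{lem:barrier} applies to both regions. It shows that the part of $[P\cup B]\cup[P'\cup B]$ in the strip is closed, and contains no path from $P$ to $P'$. This set contains $A\cap\Lambda$, so we have a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower} for unbalanced families]
Let $\eps$ be small, put $c_j=j\eps$, and let $J$ be the largest integer with $\psi(c_{J+1})>0$. Choose $\delta>0$ so that $\chi(c_j)+23\delta\le\chi(c_{j+1})$ for all $j$, and set
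\[
W_j:=Np^{-\chi(c_j)-20\delta},\qquad h:=\lfloor p^\delta N\rfloor,\qquad m:=\lfloor\eps NL/h\rfloor-5.
\]
We take $d=W_J$. Suppose that the origin lies in a spanning subset of $A$ of size in $[d,C_1d]$. By~\eqref{eq:AL}, this set contains spanning sets $Z_1\subset\dots\subset Z_J$, where $Z_j$ has size in $[W_j,C_1W_j]$. At the cost of a factor $p^{-O(1)}$, fix a site of $Z_1$.

Divide the plane into horizontal bands of $h$ rows. A \emph{$j$-lane} is the part of a band within horizontal distance $C_1W_j$ of the fixed site. Only $p^{-O(1)}$ of them can meet $[Z_j]$. Proposition~\ref{prop:lane} applies to the $j$-lanes with $\zeta=\chi(c_j)+21\delta$, and then $\psi_*\ge\psi(c_{j+1})>0$. Note that the part of $[Z_j]$ in a $j$-lane is contained in the set $X$ of that lane.

We claim that, outside an event of probability $\exp(-\Omega(p^{-\delta}N))$, at least $jm$ of these $j$-lanes are open, for each $j$.

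By the second bound of Proposition~\ref{prop:lane} and independence, we may assume that $[Z_j]$ meets at most $p^{-2\delta}$ lanes. Call a union of consecutive $j$-lanes of height at most $c_jNL$ a \emph{layer}. By~\eqref{eq:energy}, we may also assume that the conclusion of Lemma~\ref{lem:layer} holds in every relevant layer, even after any $4N$ sites are added to $A$.

Suppose that fewer than $jm$ lanes are open. In each lane that meets $[Z_j]$ and is not open, choose at most $N$ sites meeting every crossing. Let $S$ be the union of these sets. A component $Y$ of $[Z_j]\setminus S$ can cross only open lanes. So $Y$ and the sites adjacent to it lie in a layer $\Lambda$ consisting of a run of open lanes, possibly empty, and two more lanes on each side. We have
\[
Y\subset[(A\cup S)\cap\Lambda]\qquad\text{and}\qquad|S\cap\Lambda|\le4N,
\]
and $O(p^{-2\delta})$ layers suffice for all the components. Hence the large components of $[Z_j]\setminus S$ meet $O(Np^{-\chi(c_j)-12\delta})$ columns. The others are adjacent to $S$, so together with $S$ they meet $O(p^{-2\delta}N)$ columns. Thus both the width and the height of $[Z_j]$ are $o(W_j)$. This contradiction proves the claim.

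For $j=1,\dots,J$ in turn, we can now choose $m$ open $j$-lanes in bands not chosen before. The number of possible choices is $p^{-O(Jm)}=e^{o(\Phi)}$, and lanes in different bands are independent. By Proposition~\ref{prop:lane}, the probability that such a choice exists is at most
\[
e^{o(\Phi)}\prod_{j=1}^Jp^{(\psi(c_{j+1})-o(1))hm}
=\exp\bigg(-\Big(\eps\sum_{j=1}^J\psi(c_{j+1})-o(1)\Big)\Phi\bigg).
\]
Since $\psi$ is non-increasing and at most $R$, we have $\eps\sum_j\psi(c_{j+1})\ge\lambda-2R\eps$. As $\eps$ was arbitrary, this completes the proof.
\end{proof}

\section{Balanced families, and the proof of Theorem~\ref{thm:main}}\label{sec:bal}

Now let $\U$ be balanced, with the notation of Section~\ref{sec:upperbal}. We follow the method of hierarchies of Holroyd~\cite{Hol}, which was adapted to polygons in~\cite{DH}, and we write it as an induction on the perimeter. Two points let us do without symmetry. Merging droplets are compared through sums of support vectors, and a frozen direction is controlled by a nearby firm one.

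Fix $\eps$ and $M$. Then choose $\eta>0$ sufficiently small, $\delta>0$ much smaller, and finally $k_0$ large. Implicit constants may depend on $\eps$ and $M$, but not on $\eta$ or $\delta$.

For $a\in\K$, let $U(a)$ be the infimum of the $\eps$-cost of a sequence of moves from $0$ to a vector $b$ such that $P(b)$ contains a translate of $P(a)$. The function $U$ is increasing and invariant under translations of $P(a)$, and
\begin{equation}\label{eq:U}
U(a+a')\le U(a)+U(a')\qquad\text{and}\qquad U(s\one)=O(s).
\end{equation}
For the first inequality, follow a sequence for $a$, ending at $b$, and then follow $b$ plus a sequence for $a'$. Adding $b$ only lengthens the sides. For the second, make a single move to the support vector of a multiple of $P_1$.

Let $a'\le a$ be in $\K$. We write $\Delta(a',a)$ for the event that the closure of $P(Na')\cup(A\cap P(Na))$ has a connected subset that meets $P(Na')$ and has support vector $Na$. This event depends only on $B:=A\cap P(Na)\setminus P(Na')$.

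\begin{lemma}\label{lem:delta}
If $|a|=O(M)$ and $\delta\le|a|-|a'|\le3\delta$, then
\[
\P_p\big(\Delta(a',a)\big)\le\exp\Big(-(1-\eps)\big(U(a)-U(a')\big)N\Big).
\]
\end{lemma}

\begin{proof}
We have $\|a-a'\|_\infty=O(\delta)$, so $U(a)-U(a')=O(\delta)$ by~\eqref{eq:U}. For each frozen $u$, fix a firm direction $u'$ with no helping sets, at an angle of at most $\eta^2\delta$ from $u$. Take $r$ from Lemma~\ref{lem:barrier}, for these directions and those of $\V$. Say that $B$ is \emph{tame} if:
\begin{enumerate}
\item[(i)] the large components of $[B]$ have total size at most $\eta^2\delta N$;
\item[(ii)] $B$ has at most $\eta^2\delta N/k_0$ disjoint sets of $\alpha+1$ sites with diameter at most $r$;
\item[(iii)] within distance $O(\delta N)$ of the vertices of $P(Na')$, the set $B$ has at most $\eta\delta N$ disjoint helping sets for lines with normals in $\V$.
\end{enumerate}
The expected numbers of the sets in (ii) and (iii) are $o(N)$ and $O(\delta^2N)$. Together with Lemma~\ref{lem:sparse}$(b)$, this shows that $B$ fails to be tame with probability at most $\delta^{\Omega(\eta^2\delta N)}$. As $\delta$ is small, this is negligible compared with the claimed bound.

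Suppose then that $B$ is tame and $\Delta(a',a)$ occurs. Call a line \emph{dirty} if it passes within $3k_0$ of a large component of $[B]$, or of a set as in (ii). In any one direction, the dirty lines are covered by strips of total width $O(\eta^2\delta N)$. Consider a lattice line beyond $P(Na')$, with one of our firm normals, such that the connected set extends more than $r$ past it. By Lemma~\ref{lem:barrier}, this line is dirty or occupied by $B$. Applying this to the directions $u'$, we obtain
\begin{equation}\label{eq:frozen}
a_u-a'_u\le\eta\delta\qquad\text{for every frozen }u.
\end{equation}

For $u\in\V$, erect a rectangle of height $(a_u-a_u')N$ on the $u$-side of $P(Na')$. These rectangles are disjoint. The rest of $P(Na)$ beyond the line of this side lies within $O(\delta N)$ of a vertex of $P(Na')$. So by (iii), all but $O(\eta\delta N)$ of the lines between the two $u$-sides are occupied within the rectangle.

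Divide these lines into groups of $t=\lceil\eta^{-1/2}\rceil$, separated by bounded gaps so that the groups are independent. Round $\len_u(a')$ up to a positive multiple of $\eps/2$. By the definition of $g_u$, a group is fully occupied with probability at most $2\exp\big(-td_u\,g_u(\len_u(a')+\eps/2)\big)$. Summing over the sets of exceptional groups, we find that the probability of the present case is at most
\begin{equation}\label{eq:J}
\exp\big(-(I-O(\sqrt\eta\,\delta))N\big),\quad\text{where}\quad I:=\sum_{u\in\V}(a_u-a_u')\,g_u\big(\len_u(a')+\eps/2\big).
\end{equation}
By~\eqref{eq:frozen} and the assumption $|a|-|a'|\ge\delta$, we have $I=\Omega(\delta)$.

It remains to compare $I$ with $U$. By~\eqref{eq:U}, at a cost of $U(a')+O(\eta\delta)$ we can reach a vector $b$ which, after a translation, satisfies $b\ge a'+\eta\delta\one$. By~\eqref{eq:frozen}, the pair $b\le b\vee a$ is a move, and it changes each coordinate by $O(\delta)$. If $a_u>b_u$, then the $u$-side of $P(b\vee a)$ contains that of $P(a)$. So both $\len_u(b)$ and $\len_u(b\vee a)$ are at least $\len_u(a')-O(\delta)$. The move therefore costs at most $I$, and $U(a)-U(a')\le I+O(\eta\delta)$. With~\eqref{eq:J}, this proves the lemma.
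\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower} for balanced families]
Let $q(a)$ be the probability that $A$ contains a spanning set with support vector $Na$. As the directions of $\T$ are stable, the closure of such a set has the same support vector. We claim that, for a large constant $C=O(1)$ and all $a$ with $\delta\le|a|=O(M)$,
\begin{equation}\label{eq:q}
q(a)\le\exp\Big(-\big((1-\eps)U(a)+C\delta-o(1)\big)N\Big).
\end{equation}
We use induction on $\lfloor|a|/\delta\rfloor$. There are boundedly many steps, so factors of $p^{-O(1)}$ are absorbed by the error term. If $|a|\le4\delta$, then $U(a)=O(\delta)$, while $q(a)\le\delta^{\Omega(\delta N)}$ by Lemma~\ref{lem:sparse}.

Let $|a|>4\delta$. Split the spanning set in two, as in Section~\ref{sec:tools}. If one part has perimeter greater than $|a|-\delta$, in units of $N$, then pass to that part and repeat. We end with two disjoint spanning sets, whose support vectors $Na_1$ and $Na_2$ satisfy
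\[
|a_2|\le|a_1|\le|a|-\delta<|a_1\vee a_2|.
\]
Their closures meet or are adjacent, so $P(a_1\vee a_2)$ lies in a translate of $P(a_1+a_2+o(1)\one)$.

Suppose first that $|a_2|\le\delta$. Then $|a_1|\ge|a|-3\delta$, and $\Delta(a_1,a)$ occurs. This event is independent of the sites in $P(Na_1)$. So~\eqref{eq:q} follows in this case from Lemma~\ref{lem:delta} and the induction hypothesis.

Otherwise the induction hypothesis applies to both $a_1$ and $a_2$, and the BK inequality bounds the probability by $q(a_1)q(a_2)$. By~\eqref{eq:U}, we have $U(a)\le U(a_1)+U(a_2)+O(\delta)$. The second term $C\delta$ in the product pays for this error, which proves~\eqref{eq:q}.

Now take $d$ to be a large constant times $MN$. A spanning set of size in $[d,C_1d]$ has $M\le|a|=O(M)$, and so $U(a)\ge\lambda(\eps,M)$. There are $p^{-O(1)}$ choices of $a$. The proposition follows on letting $\eps\to0$ and $M\to\infty$.
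\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds were proved in Section~\ref{sec:upper}. For the lower bounds, choose $p$ so that $2\log n=(\lambda-2\eps)\Phi$, and take $d$ from Proposition~\ref{prop:lower}. If $[A]=\Z_n^2$, then the spanning algorithm on the torus produces a spanning set of size in $[d,C_1d]$. Since $d=o(n)$, we may view it as a subset of $\Z^2$. Hence
\[
\P_p\big([A]=\Z_n^2\big)\le n^2e^{-(\lambda-\eps)\Phi}=e^{-\eps\Phi}\to0.
\]
Solving for $p$, and noting that $L\sim\alpha^{-1}\log\log n$, gives the lower bounds.
\end{proof}

\section{Further discussion and open problems}\label{sec:open}

\subsection{Examples}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In both cases there is a finite set $K=-K$ that generates $\Z^2$, such that every rule contains at least half of $K\setminus\{0\}$. Count the pairs consisting of an infected site and an uninfected site whose difference is in $K$. This number does not increase when a site becomes infected, so $\U$ has linear perimeter.

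In case $(a)$, the set $\Q$ consists of the axis directions, so it suffices to check voracity for $u=e_2$. Suppose that $Z$ spreads, say to the right, and let $x_0$ lie to the right of $Z$. Consider the first site outside $\H$ to be infected in $\{x\ge x_0\}$. It must use all $a$ sites of the cross to its left and all $b$ sites beneath it, and the latter must lie in $\H$. So this site is $(x_0,0)$. Hence a half-line is infected. The statement about nearest neighbours follows because a critical family has no rule of size one.

In case $(b)$ there are finitely many stable directions, so there is no drift. Voracity is Proposition~1.2 of~\cite{DH}. That result states that, for a threshold rule with such a neighbourhood, any set of $\alpha(u)$ sites that spreads along an isolated stable direction $u$ infects all of $\ell_u$.
\end{proof}

The formula~\eqref{eq:lambdaunbal} is often easy to evaluate. For the Duarte model, whose rules are the two-element subsets of $\{(-1,0),(0,1),(0,-1)\}$, we have $\alpha=1$ and $\chi(c)=c$, and both vertical directions have drift. One site can raise two rows, and two consecutive empty rows are never infected. Hence $\varphi^\pm(\xi)=(1-\xi)_+/2$ and $\lambda=1/4$, which recovers the constant $1/8$ of~\cite{Duarte}.

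For an example with drift and any difficulty $\alpha$, take the two rules
\[
\{(-1,0),(0,1),\dots,(0,\alpha)\}\qquad\text{and}\qquad\{(-1,0),(0,-1),\dots,(0,-\alpha)\}.
\]
The helping sets for a column consist of $\alpha$ consecutive sites in it, so $\chi(c)=c$. Every new row needs a site of its own, and one site suffices, so $\varphi^\pm(\xi)=(1-\xi)_+$. Therefore
\[
p_c(\Z_n^2,\U)=\bigg(\frac{1+o(1)}{4\alpha^2}\cdot\frac{(\log\log n)^2}{\log n}\bigg)^{1/\alpha}.
\]

A new effect appears when the advancing end of a droplet has several sides of difficulty $\alpha$. The most likely obstacles are then bent, and the exponent~\eqref{eq:chi} changes slope at $c=\alpha/\bar\kappa$. This does not happen in the models of~\cite{DE,Duarte}.

\subsection{The hypotheses}

Linear perimeter rules out the formation of large, finely patterned infected regions from few sites. We have verified it only for families whose rules each contain at least half of a symmetric neighbourhood. A positive answer to the following question, together with Theorem~\ref{thm:main}, would give a sharp threshold for every critical threshold rule with a convex symmetric neighbourhood.

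\begin{problem}
Does every unbalanced critical threshold rule with a convex symmetric neighbourhood have linear perimeter?
\end{problem}

Without voracity, a growing droplet need not fill the lines it passes through; see~\cite[Section~6]{DH} for examples. Our upper and lower bounds then no longer describe the same mechanism. It is natural to ask whether the perimeter condition is enough on its own.

\begin{problem}
Does every critical update family with linear perimeter have a sharp threshold?
\end{problem}

\end{document}
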